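\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ql}{\mathrm{ql}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\Large\textbf{Property A and the Completions of Roe Algebras}}

\vspace{0.5cm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a metric space with bounded geometry has property A if and only if its maximal and reduced Roe algebras coincide, and if and only if its Roe algebra equals its quasi-local algebra. The same holds for uniform Roe algebras. In particular, a countable group $\Gamma$ is exact if and only if the maximal and reduced crossed products of $\ell^\infty(\Gamma)$ agree. The geometric ingredient is that every space without property A contains regular graphs of arbitrarily large girth at a fixed scale. The analytic ingredient is a sampling lemma for the non-tempered spectrum of such graphs, which requires no expansion.
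\end{abstract}

\section{Introduction}

Higher indices of elliptic operators lie in the $K$-theory of the Roe algebra, and the coarse Novikov conjecture asserts that the resulting assembly map is injective. The conjecture holds under various embedding hypotheses \cite{Yu00,CWY13}, and it was recently proved for finite products of fibred coarsely embeddable spaces \cite{GLW26}. It fails in general \cite{OAI26a,OAI26b}. The choice of completion matters throughout this theory. A fibred coarse embedding into Hilbert space gives an isomorphism theorem for the maximal Roe algebra \cite{CWY13}. For the reduced algebra, the method of \cite{GLW26} passes to quotients by ghostly ideals and gives injectivity. A third candidate is Roe's algebra of quasi-local operators \cite{Roe96}.

For a space $X$ with bounded geometry, the three algebras are related by canonical maps
\[
C^*_{\max}(X)\twoheadrightarrow C^*(X)\hookrightarrow C^*_{\ql}(X).
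\]
If $X$ has Yu's property A, then the first map is an isomorphism by \v Spakula--Willett \cite{SW13}, and the second by \v Spakula--Zhang \cite{SZ20}, building on \cite{ST19}.

To our knowledge, both converses have remained open. The first is the weak containment problem for the coarse groupoid; see \cite{SW13,BEW20}. For general groupoids, weak containment does not imply amenability \cite{Wil15}. For the second, Ozawa \cite{Oza23} showed that the inclusion is proper for spaces containing expanders. His construction uses expansion, so it does not reach the coarsely embeddable spaces without property A found in \cite{AGS12}.

We prove both converses, together with two geometric characterizations of property A.

\begin{theorem}\label{intro}
For a discrete metric space $X$ with bounded geometry, the following are equivalent.
\begin{enumerate}
\item[\textnormal{(1)}] $X$ has property A.
\item[\textnormal{(2)}] The map $C^*_{\max}(X)\to C^*(X)$ is an isomorphism.
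\item[\textnormal{(3)}] $C^*(X)=C^*_{\ql}(X)$.
\item[\textnormal{(4)}] For every $r$, the finite $3$-regular graphs with vertices in $X$ and edges of length at most $r$ have bounded girth.
\item[\textnormal{(5)}] Every bounded geometry space that admits a regular map to $X$ coarsely embeds into Hilbert space.
\end{enumerate}
In \textnormal{(2)} and \textnormal{(3)} one may use the uniform algebras instead.
\end{theorem}

The implications from (1) are known or easy. The content of the theorem is that each of the other conditions forces property A. Condition (4) says that Willett's large girth obstruction \cite{Wil11} is the only obstruction to property A. Condition (5) measures the gap between property A and coarse embeddability.

For groups, the theorem reads as follows.

\begin{corollary}\label{groups}
For a countable group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item[\textnormal{(1)}] $\Gamma$ is exact.
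\item[\textnormal{(2)}] $\ell^\infty(\Gamma)\rtimes_{\max}\Gamma=\ell^\infty(\Gamma)\rtimes_r\Gamma$.
\item[\textnormal{(3)}] Every quasi-local operator on $\ell^2(\Gamma)$ lies in $\ell^\infty(\Gamma)\rtimes_r\Gamma$.
\item[\textnormal{(4)}] No Cayley graph of $\Gamma$ with respect to a finite subset contains finite $3$-regular subgraphs of arbitrarily large girth.
\end{enumerate}
\end{corollary}

Non-exact groups are constructed by embedding graphs of large girth into Cayley graphs \cite{Osa20}. By the corollary, every non-exact group contains such graphs.

The proof starts from Elek's theorem \cite{Ele21} that a space without property A contains finite sets all of whose small subsets expand. In such a set we select long edges at random and delete the short cycles. The cycle count is the one used in percolation on non-amenable graphs \cite{PS00}. The resulting statement is a coarse analogue of the solutions of von Neumann's problem by Whyte \cite{Why99} and Gaboriau--Lyons \cite{GL09}. For expanders, Lipschitz subgraphs of large girth were constructed earlier by Kun \cite{Kun13}.

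On a graph of large girth, every choice of signs on the edges is locally trivial. We show that the maximal norm ignores the signs, whereas the reduced norm detects them by \cite{MSS15}. This separates the first two algebras.

Quasi-locality takes more work. We add many copies of a ghost operator, each conjugated by random signs. On an expander this is close to Ozawa's use of random subspaces. In general the commutators with Lipschitz functions leave the ghost part of the spectrum, and they must be bounded independently of the number of copies. Lemma~\ref{sampling} provides this control.

\medskip
\noindent\textbf{Organization.}
Section~2 fixes notation and states the results we quote. Section~3 constructs the large girth subgraphs and applies them to maximal Roe algebras and coarse embeddings. Section~4 proves the sampling lemma and constructs quasi-local operators outside the Roe algebra. Section~5 deduces the main theorem and its consequences.

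\section{Preliminaries}

Throughout, $(X,d_X)$ is a discrete metric space with \emph{bounded geometry}: $N_r:=\sup_x|B(x,r)|$ is finite for every $r$.

\medskip
\noindent\textbf{Graphs and maps.}
Let $\G_r(X)$ be the graph with vertex set $X$ in which distinct points are adjacent if their distance is at most $r$. Subgraphs need not be induced. The \emph{girth} of a graph $Y$ is the length of a shortest cycle, and $d_Y$ is its path metric. A map $u:Z\to X$ is \emph{regular} if its fibres have uniformly bounded cardinality and, for each $r$, it sends pairs at distance at most $r$ to pairs at uniformly bounded distance.

\medskip
\noindent\textbf{Property A.}
The space $X$ has \emph{property A} if for all $r,\varepsilon>0$ there are $S$ and probability measures $\mu_x$, supported in $B(x,S)$, such that $\|\mu_x-\mu_y\|_1\le\varepsilon$ whenever $d_X(x,y)\le r$. This property is a coarse invariant and implies coarse embeddability into Hilbert space \cite{Yu00}.

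\begin{definition}
Let $H$ be either $\C$ or $\ell^2(\mathbb N)$. A bounded operator $T$ on $\ell^2(X;H)$ has \emph{finite propagation} if its entries $T(x,y)$ vanish when $d_X(x,y)$ is large. It is \emph{locally compact} if $\chi_FT$ and $T\chi_F$ are compact for all finite $F$. It is \emph{quasi-local} if
\[
\lim_{r\to\infty}\ \sup\{\|\chi_AT\chi_B\|:d_X(A,B)>r\}=0 .
\]
Let $\C[X;H]$ be the $*$-algebra of locally compact operators of finite propagation. We write $C^*(X;H)$ for its norm closure, and $C^*_{\max}(X;H)$ for its completion in the supremum norm over all $*$-representations \cite{GWY08}. The locally compact quasi-local operators form $C^*_{\ql}(X;H)$.
\end{definition}

For $H=\ell^2(\mathbb N)$ these are the algebras in the introduction. For $H=\C$ they are the uniform versions.

\begin{theorem}[\cite{SW13,SZ20}]\label{known}
If $X$ has property A, then $C^*_{\max}(X;H)=C^*(X;H)=C^*_{\ql}(X;H)$.
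\end{theorem}

The next statement combines two results: metric sparsification implies operator norm localization \cite{CTWY08}, and the latter implies property A \cite{Sak14}.

\begin{theorem}\label{msp}
Suppose that for every $r$ there is $S$ with the following property. Every finitely supported probability measure on $X$ gives mass at least $1/2$ to some union of sets of diameter at most $S$ whose mutual distances exceed $r$. Then $X$ has property A.
\end{theorem}

We also use three facts from combinatorics.

\begin{theorem}[\cite{PRS95}]\label{prs}
For every $d\ge3$ there is $c_d$ such that a finite graph with maximum degree $\Delta\ge2$ and average degree at least $c_d\log\Delta$ has a non-empty $d$-regular subgraph.
\end{theorem}

\begin{theorem}[\cite{MSS15}]\label{mss}
The edges of a finite $3$-regular graph can be given signs $\pm1$ so that all eigenvalues of the signed adjacency matrix are at most $2\sqrt2$.
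\end{theorem}

\begin{theorem}[Local lemma {\cite[Lemma 5.1.1]{AS}}]\label{lll}
Consider finitely many events $A_i$, each determined by some of a family of independent random variables. Write $j\sim i$ if $j\neq i$ and the two events share a variable. If there are $x_i\in[0,1)$ with $\mathbb P(A_i)\le x_i\prod_{j\sim i}(1-x_j)$ for all $i$, then with positive probability no $A_i$ occurs.
\end{theorem}

\section{Large girth subgraphs and maximal Roe algebras}

\subsection{Expansion of small sets}

The following lemma is Elek's theorem \cite{Ele21}, which is stated there for graphs. We include the argument for metric spaces.

\begin{lemma}\label{elek}
If $X$ does not have property A, there are $r_0>0$ and $0<\varepsilon\le1$ such that for every $s$ there is a non-empty finite set $F\subseteq X$ with the following property. For every $E\subseteq F$ with $|E|\le s$, at least $\varepsilon|E|$ points of $F\setminus E$ lie within distance $r_0$ of $E$.
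\end{lemma}

\begin{proof}
Suppose not. Then for all $r,\varepsilon$ there is $s$ such that every non-empty finite $F$ has a non-empty subset $E$ with $|E|\le s$ and fewer than $\varepsilon|E|$ neighbours in $F\setminus E$, in the graph $\G_r(X)$. Remove $E$ and its neighbours, and repeat. We conclude:
\begin{itemize}
\item[$(*)$] from every finite $F$ one can delete at most $\varepsilon|F|$ points so that the components of the rest have at most $s$ points.
\end{itemize}

Fix $r$, put $N=N_r$, and let $\mu$ be a finitely supported probability measure. Discard from its support each $x$ that has a neighbour $y$ with $\mu(y)>10N\mu(x)$. This costs mass at most $1/10$. On the remaining points, $j(x)=\lfloor\log_{10N}\mu(x)\rfloor$ changes by at most $1$ along an edge. Discard the lightest residue class of $j$ modulo $10$, at a cost of at most $1/10$.

On each remaining component, $\mu$ varies by a factor of at most $(10N)^9$. Apply $(*)$ to each component with $\varepsilon=(10N)^{-9}/10$. This again costs at most $1/10$. The final components have diameter at most $rs$ and mutual distances greater than $r$. By Theorem~\ref{msp}, $X$ has property A, a contradiction.
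\end{proof}

\subsection{Regular subgraphs of large girth}

\begin{theorem}\label{girth}
Suppose that $X$ does not have property A, and let $d\ge3$. Then there is $r$ such that, for every integer $g\geq3$ and every finite $K\subseteq X$, the graph $\G_r(X)$ has a finite connected $d$-regular subgraph of girth greater than $g$ that is disjoint from $K$.
\end{theorem}

\begin{proof}
Take $r_0,\varepsilon$ from Lemma~\ref{elek}, and put $N=N_{r_0}$ and $\kappa=1-\varepsilon^2/(4N^2)$. Choose $\lambda\ge9$ with $\lambda-7\ge c_d\log(\lambda^2)$, and then an integer $m$ with $\lambda\kappa^m\le1/2$. Put $r=mr_0$. These choices do not depend on $g$ or $K$.

Apply Lemma~\ref{elek} with $s\ge\max(N^{mg},\lambda^2|K|)$. The resulting set $F$ has more than $s$ points, since otherwise we could take $E=F$. Let $\Delta$ be the Laplacian of the subgraph of $\G_{r_0}(X)$ induced on $F$. The matrix $P=1-\Delta/(2N)$ is symmetric, stochastic and positive semidefinite.

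Let $\xi$ be a real function supported on at most $s$ points. Summing over the level sets of $\xi^2$ and using Cauchy--Schwarz gives
\[
\varepsilon\|\xi\|^2\le\sum_{\{x,y\}\text{ edge}}|\xi(x)^2-\xi(y)^2|
\le\ip{\Delta\xi}{\xi}^{1/2}(2N)^{1/2}\|\xi\|.
\]
Hence the compression of $P$ to any set of at most $s$ points has norm at most $\kappa$. Walks of length $t\le mg$ from a given point stay in such a set. Therefore
\begin{equation}\label{return}
P^t(x,y)\le\kappa^t\qquad(t\le mg).
\end{equation}

Join distinct points $x,y\in F$ independently with probability $\lambda P^m(x,y)\le1/2$. This gives a random subgraph of $\G_r(X)$, for which we have three estimates.
\begin{itemize}
\item The expected number of edges is $\frac12\sum_x\lambda(1-P^m(x,x))\ge(\frac\lambda2-\frac14)|F|$.
\item By \eqref{return}, the expected number of cycles of length $\ell\le g$ is at most $\lambda^\ell\operatorname{tr}P^{m\ell}\le2^{-\ell}|F|$. The sum over $3\le\ell\le g$ is at most $|F|/4$.
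\item We have $\E\deg(x)^2\le\lambda^2+\lambda\le2\lambda^2$. So the expected number of edges at vertices of degree greater than $\lambda^2$ is at most $\lambda^{-2}\sum_x\E\deg(x)^2\le2|F|$.
\end{itemize}
Delete one edge from each cycle of length at most $g$, and all edges at vertices of degree greater than $\lambda^2$. For some outcome, at least $(\frac\lambda2-\frac52)|F|$ edges remain. Now delete the at most $\lambda^2|K|\le|F|$ edges meeting $K$.

The remaining graph has girth greater than $g$, maximum degree at most $\lambda^2$, and average degree at least $\lambda-7$. By Theorem~\ref{prs} it has a $d$-regular subgraph. Any component of that subgraph is as required.
\end{proof}

\subsection{Signed graphs}

In this subsection $X$ does not have property A. By Theorem~\ref{girth}, some $\G_r(X)$ contains pairwise disjoint finite connected $3$-regular subgraphs $Y_n$ whose girths $g_n$ tend to infinity. Give their edges signs $\sigma(x,y)$ as in Theorem~\ref{mss}. Let $A_n$ be the signed adjacency matrix of $Y_n$, and let $A=\bigoplus_nA_n$, extended by zero to $\ell^2(X)$. Then $A$ has finite propagation and $-3\le A\le2\sqrt2$.

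\begin{proposition}\label{max}
Let $e$ be the projection onto a unit vector $v\in H$, and put $a=(A+3)\otimes e\in\C[X;H]$. Then $\|a\|\le3+2\sqrt2$ and $\|a\|_{\max}\ge6$.
\end{proposition}

\begin{proof}
The first bound is clear. For the second, fix $0<\lambda<1$. If $x,y\in Y_n$ and $d_{Y_n}(x,y)<g_n/2$, there is a unique shortest path from $x$ to $y$. Let $k_n(x,y)$ be $\lambda^{d_{Y_n}(x,y)}$ times the product of the signs along it. Otherwise put $k_n(x,y)=0$.

We claim that if $B\subseteq Y_n$ has at most $N$ points and $g_n>4N\ell$, then
\begin{equation}\label{localpd}
\bigl(k_n(x,y)\bigr)_{x,y\in B}\ \ge\ -N\lambda^\ell
\end{equation}
as a symmetric matrix. Partition $B$ into the classes of the equivalence relation generated by $d_{Y_n}(x,y)\le\ell$. Each class lies in a ball of radius $N\ell$, which lifts isometrically to the universal covering tree. On this ball,
\[
k_n(x,y)=s(x)s(y)\lambda^{d_{Y_n}(x,y)},
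\]
where $s(x)$ is the product of the signs from the centre to $x$. The kernel $\lambda^{d(x,y)}$ is positive definite on a tree, so the diagonal blocks are positive semidefinite. All other entries have modulus at most $\lambda^\ell$. This proves \eqref{localpd}.

Let $\mathcal D$ be the unital $*$-algebra of all bounded operators of finite propagation on $\ell^2(X;H)$. For $S\in\mathcal D$ put
\[
\varphi_n(S)=\frac1{|Y_n|}\sum_{x,y\in Y_n}k_n(x,y)\ip{S(x,y)v}{v}.
\]
If $S$ has propagation at most $R$, then $|\varphi_n(S)|\le N_R\|S\|$. Let $\varphi$ be the limit of the $\varphi_n$ along a free ultrafilter. We have
\[
\varphi_n(S^*S)=\frac1{|Y_n|}\sum_{z\in X}\ \sum_{x,y\in Y_n\cap B(z,R)}k_n(x,y)\ip{S(z,y)v}{S(z,x)v}.
\]
By \eqref{localpd}, this is at least $-N_R\lambda^\ell\|S\|^2$ once $g_n>4N_R\ell$. Since $\ell$ is arbitrary, $\varphi(S^*S)\ge0$. Also $\varphi(1)=1$.

The algebra $\mathcal D$ is generated by the $C^*$-algebra $\ell^\infty(X,\mathcal B(H))$ and by the partial isometries of partial translations. Hence the GNS representation of $\varphi$ is by bounded operators. Restricting it to $\C[X;H]$ gives $\|a\|_{\max}\ge\varphi(a)=3+3\lambda$. Let $\lambda\to1$.
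\end{proof}

The same signs produce relative expanders in the sense of \cite{AT15}.

\begin{proposition}\label{lift}
There is a space $Z$ with bounded geometry that admits a regular map to $X$ and does not coarsely embed into Hilbert space.
\end{proposition}

\begin{proof}
Let $Z_n$ be the double cover of $Y_n$ with vertex set $Y_n\times\{\pm1\}$, in which $(x,s)$ is adjacent to $(y,\sigma(x,y)s)$. It is connected because $3$ is not an eigenvalue of $A_n$. Let $Z$ be the coarse disjoint union of the $Z_n$. The projection $Z\to X$ is regular.

A path from $(x,1)$ to $(x,-1)$ projects to a closed walk that is not null-homotopic, so its length is at least $g_n$. Suppose that a map $f$ from $Z$ to Hilbert space sends adjacent vertices to points at distance at most $C$. Put $u(x)=f(x,1)-f(x,-1)$. Then
\[
(3-2\sqrt2)\sum_{x\in Y_n}\|u(x)\|^2
\le\sum_{\{x,y\}\text{ edge}}\|u(x)-\sigma(x,y)u(y)\|^2\le6C^2|Y_n|.
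\]
So every $Y_n$ contains a point with $\|u(x)\|\le6C$. Since $g_n\to\infty$, the map $f$ is not a coarse embedding.
\end{proof}

\section{Quasi-local operators on graphs of large girth}

In this section we fix
\[
\theta=1/16,\qquad d=2^{18},\qquad\text{so that}\qquad 2\sqrt{d-1}/d\le\theta^2 .
\]
Let $Y$ be a finite $d$-regular graph, and let $P$ be its adjacency matrix divided by $d$. Let $q$ be the spectral projection of $P$ for $\{|t|\ge\theta\}$, and let $E$ be its range. We work with real vectors, since complexification does not change operator norms. Scalar matrices act coordinatewise on $\ell^2(Y;\R^K)$, and $E^K$ denotes the set of vectors all of whose coordinates lie in $E$.

If the girth of $Y$ exceeds $2j$, then closed walks of length $2j$ lift to closed walks in the $d$-regular tree. The random walk operator of that tree has norm $2\sqrt{d-1}/d$. Hence
\begin{equation}\label{rows}
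\|P^j\delta_x\|\le\theta^{2j},\qquad\|q\delta_x\|\le\theta^{-j}\|P^j\delta_x\|\le\theta^j .
\end{equation}

\subsection{A sampling lemma}

The next lemma says that one labelling of $Y$ can look independent of all vectors in $E^K$ at once. The required girth does not depend on the size of $Y$. The proof combines an energy decrement, as in the perceptron algorithm or in \cite{FK99}, with the use of the local lemma on connected sets in \cite{BL06}.

\begin{lemma}\label{sampling}
For every integer $L\ge1$ and every $\varepsilon>0$ there is $g$ with the following property.

Let $Y$ be a finite $d$-regular graph of girth greater than $g$, and let $K\le L$. Let $w=(w_y)_{y\in Y}$ be independent random variables with finitely many values. Let $U(z)\subseteq Y$ be sets such that
\[
z\in U(z),\qquad|U(z)|\le L,\qquad y\in U(z)\iff z\in U(y).
\]
For $\zeta:Y\to\R^K$ put $|\zeta|_z=\max\{|\zeta_i(y)|:y\in U(z),\ i\le K\}$. Suppose we are given at most $L$ families $(\Phi_z)_{z\in Y}$ of real functions $\Phi_z(w,\zeta)$ such that:
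\begin{enumerate}
\item[\textnormal{(a)}] $\Phi_z$ depends only on $w_y$ and $\zeta(y)$ for $y\in U(z)$;
\item[\textnormal{(b)}] $\Phi_z(w,t\zeta)=t^2\Phi_z(w,\zeta)$ for $t\ge0$;
\item[\textnormal{(c)}] $|\Phi_z(w,\zeta)-\Phi_z(w,\zeta')|\le L|\zeta-\zeta'|_z$ whenever $|\zeta|_z,|\zeta'|_z\le1$.
\end{enumerate}
Then there is a value of $w$ for which every family satisfies
\[
\sum_z\Phi_z(w,\zeta)\le\sum_z\E\,\Phi_z(\cdot,\zeta)+\varepsilon\|\zeta\|^2
\qquad\text{for all }\zeta\in E^K .
\]
\end{lemma}

\begin{proof}
The letters $C,C_1$ denote constants depending only on $L$. We will choose $0<\gamma\le1/2$ and an integer $R\ge1$ at the end, and take $g=2R$. Put
\[
B=\theta^{-R}P^R,\qquad\delta=\theta^R .
\]
By \eqref{rows}, the rows of the symmetric matrix $B$ have $\ell^2$-norm at most $\delta$. Every $\zeta\in E^K$ can be written as $B\xi$ with $\|\xi\|\le\|\zeta\|$.

\medskip
\noindent\emph{Step 1: dyadic decomposition.}
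Let $\phi(s)=\max(0,1-|\log_2s-1|)$ for $s>0$, and $\phi(0)=0$. Put
\[
\Psi_z(\zeta)=\phi(|\zeta|_z)\bigl(\Phi_z(w,\zeta)-\E\,\Phi_z(\cdot,\zeta)\bigr).
\]
This random variable has mean zero and vanishes unless $1\le|\zeta|_z\le4$. It is bounded by $C$, and it is $C$-Lipschitz in $\zeta$ for $|\cdot|_z$. By (b),
\begin{equation}\label{dyadic}
\Phi_z(w,\zeta)-\E\,\Phi_z(\cdot,\zeta)=\sum_{t\in2^{\Z}}t^2\,\Psi_z(\zeta/t).
\end{equation}

\noindent\emph{Step 2: choice of $w$.}
For an integer vector $\nu:Y\to\Z^K$ put
\[
\eta(\nu)=\gamma\delta^{-2}B^2\nu,\qquad
Z(\nu)=\sum_z\Psi_z(\eta(\nu)),\qquad
n(\nu)=\#\{z:1\le|\eta(\nu)|_z\le4\}.
\]
We show that for some $\tau\le CR/\gamma$ there is a value of $w$ such that, for all families and all $\nu$,
\begin{equation}\label{good}
Z(\nu)\le\gamma\,n(\nu)+\tau\|\nu\|_1 .
\end{equation}

For $y\in Y$ let $O(y)=U(U(B_Y(y,2R)))$, where $U$ of a set means the union of the $U(z)$ over that set. Call $y$ and $y'$ \emph{linked} if $O(y)$ meets $O(y')$. Each vertex is linked to at most $D=L^4d^{4R+2}$ vertices, including itself. The variable $Z(\nu)$ depends only on the $w_x$ with $x\in O(y)$ for some $y$ in the support of $\nu$. Moreover, $Z$, $n$ and $\|\cdot\|_1$ are additive over vectors whose supports are not linked. It therefore suffices to obtain \eqref{good} for non-zero $\nu$ whose support is connected under linking.

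Such a vector with $\|\nu\|_1=s$ can be built in $2s$ moves from any prescribed vertex of its support, by traversing a spanning tree. Each move goes to a linked vertex and adds there either zero or a signed basis vector. Put $\Lambda=L(D(2L+1))^2$. Counting all families, there are at most $\Lambda^s$ inequalities \eqref{good} of size $s$ whose support contains a given vertex.

The sum $Z(\nu)$ has $n(\nu)$ terms that can be non-zero. They can be split into $L^2$ classes, in each of which the sets $U(z)$ are disjoint and the terms are independent. The inequalities of H\"older and Hoeffding give $\E e^{uZ(\nu)}\le e^{C_1u^2n(\nu)}$. Taking $u=\gamma/C_1$, we see that \eqref{good} fails with probability at most $e^{-\gamma\tau s/C_1}$. Set
\[
\tau=C_1\gamma^{-1}\log(4e\Lambda D)\le CR/\gamma .
\]
Then the failure probability is at most $(4e\Lambda D)^{-s}$.

Give a failure event of size $s$ the weight $(4\Lambda D)^{-s}$. The events sharing a variable with it have total weight at most
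\[
sD\sum_{s'\ge1}\Lambda^{s'}(4\Lambda D)^{-s'}\le s/3 .
\]
So the product of the corresponding factors $1-x_j$ is at least $e^{-s}$. Theorem~\ref{lll} shows that any finite collection of the inequalities can be satisfied. Since $w$ has only finitely many values, one value satisfies them all. Fix it.

\medskip
\noindent\emph{Step 3: approximation by integer vectors.}
Let $\zeta=B\xi$ with $\|\xi\|\le\|\zeta\|$. Start with $\xi'=0$, and run through $t\in2^{\Z}$ in decreasing order. At stage $t$, as long as some coordinate $(y,i)$ of $B(\xi-\xi')$ has modulus greater than $\gamma t$, add
\[
\pm\gamma t\delta^{-2}B(\delta_y\otimes e_i)
\]
to $\xi'$, using the sign of that coordinate. Nothing happens for large $t$. Since $\|B(\delta_y\otimes e_i)\|\le\delta$, each addition decreases $\|\xi-\xi'\|^2$ by at least $\gamma^2t^2\delta^{-2}$. If $s_t$ is the number of additions at stage $t$, then
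\[
\sum_tt^2s_t\le\delta^2\gamma^{-2}\|\zeta\|^2 .
\]
After stage $t$ we have $\xi'=\gamma t\delta^{-2}B\nu_t$ for an integer vector $\nu_t$ satisfying
\[
\|\zeta/t-\eta(\nu_t)\|_\infty\le\gamma,\qquad
\|\nu_t\|_1\le\sum_{t'\ge t}(t'/t)s_{t'} .
\]
Summing a geometric series gives
\begin{equation}\label{cost}
\sum_tt^2\|\nu_t\|_1\le2\delta^2\gamma^{-2}\|\zeta\|^2 .
\end{equation}

\noindent\emph{Step 4: summation.}
Let $n_t=\#\{z:t/2\le|\zeta|_z\le5t\}$. Outside this set of vertices, both $\Psi_z(\zeta/t)$ and $\Psi_z(\eta(\nu_t))$ vanish. Also $n(\nu_t)\le n_t$. The Lipschitz bound and \eqref{good} give
\[
\sum_z\Psi_z(\zeta/t)\le Z(\nu_t)+C\gamma n_t\le C\gamma n_t+\tau\|\nu_t\|_1 .
\]
Finally, $\sum_tt^2n_t\le6\sum_z|\zeta|_z^2\le6L\|\zeta\|^2$. By \eqref{dyadic} and \eqref{cost},
\[
\sum_z\bigl(\Phi_z(w,\zeta)-\E\,\Phi_z(\cdot,\zeta)\bigr)
\le C\bigl(\gamma+R\theta^{2R}\gamma^{-3}\bigr)\|\zeta\|^2 .
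\]
Choose first $\gamma$ small and then $R$ large.
\end{proof}

\subsection{Construction of the operator}

Fix a smooth function $h:\R\to[0,1]$ supported in $[1/2,2]$ with $h(1)=1$. We call $f:Y\to\R$ \emph{$1$-Lipschitz} if it changes by at most $1$ along each edge. We also write $f$ for the multiplication operator.

For such $f$, the entries of $[f,P]$ are bounded in modulus by those of $P$. Hence $\|[f,P]\|\le1$ and $\|[f,e^{itP}]\|\le|t|$. Fourier inversion then gives
\begin{equation}\label{ch}
\|[f,h(P)]\|\le c_h,
\end{equation}
where $c_h$ depends only on $h$.

\begin{proposition}\label{block}
There is an absolute constant $C_0$ with the following property. Given $X$, $r$ and an integer $n\ge1$, put $k=n^2N_n^2$. If $Y$ is a finite $d$-regular subgraph of $\G_r(X)$ of sufficiently large girth, there are vectors $w_x\in\{\pm1\}^k$ $(x\in Y)$ such that the matrix
\[
T(x,y)=h(P)^2(x,y)\,\ip{w_x}{w_y}
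\]
satisfies:
\begin{enumerate}
\item[\textnormal{(i)}] $0\le T\le2$, and $T(x,x)\le1/n$ for all $x$;
\item[\textnormal{(ii)}] $\|[f,T]\|\le C_0$ for every $1$-Lipschitz $f$;
\item[\textnormal{(iii)}] $\displaystyle\frac1{k|Y|}\sum_{\substack{x,y\in Y\\0<d_X(x,y)\le n}}|\ip{w_x}{w_y}|\le\frac2n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that the girth exceeds $2k$. Let the $w_x$ be independent and uniform in $\{\pm1\}^k$. Define
\[
W:\ell^2(Y;\R^k)\to\ell^2(Y),\qquad(Wv)(x)=\ip{w_x}{v(x)},
\]
and put $V=Wh(P)$. Then $T=VV^*$ and $\|W\|=\sqrt k$. The map $W$ commutes with multiplication by functions.

\medskip
\noindent\emph{Step 1: the test functions.}
We apply Lemma~\ref{sampling} with $\varepsilon=\theta^k$ and $K=2k$, writing vectors as pairs $(\zeta,\zeta')$ of $\R^k$-valued functions. The first two families are
\[
\ip{w_z}{\zeta(z)}^2
\qquad\text{and}\qquad
\zeta_1(z)^2\sum_{\substack{y\in Y\\0<d_X(z,y)\le n}}\frac{|\ip{w_z}{w_y}|}{k}.
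\]
Their expectations are $|\zeta(z)|^2$ and at most $\zeta_1(z)^2N_n/\sqrt k=\zeta_1(z)^2/n$, respectively.

There is one more family for each $0\le m\le k$. Put $j=\lceil m/2\rceil$ and $l=\lfloor m/2\rfloor$, and define the $k\times k$ matrix
\[
M_z=\sum_xP^j(x,z)\,(w_xw_x^{T}-1).
\]
For fixed $z$, let $a$ range over $Y\sqcup\{*\}$, and set
\[
\alpha_y=\zeta(y),\quad p_y=P^{l+1}(z,y),\qquad\alpha_*=\zeta'(z),\quad p_*=1 .
\]
The family is
\[
\Phi^m_z=\sum_{a,b}p_ap_b\,|\ip{M_z\alpha_a}{\alpha_b}| .
\]

For fixed $\alpha,\beta\in\R^k$, the variables $\ip{w_x}{\alpha}\ip{w_x}{\beta}-\ip\alpha\beta$ are independent and have mean zero. Their variance is
\[
\sum_{i<i'}(\alpha_i\beta_{i'}+\alpha_{i'}\beta_i)^2\le2|\alpha|^2|\beta|^2 .
\]
By \eqref{rows}, $\E|\ip{M_z\alpha}{\beta}|\le\sqrt2\,\theta^{2j}|\alpha||\beta|$. Since $2j\ge m$ and $\|P\|\le1$, it follows that
\begin{equation}\label{mean}
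\sum_z\E\,\Phi^m_z\le\sqrt2\,\theta^m(\|\zeta\|+\|\zeta'\|)^2 .
\end{equation}

All these families satisfy (a)--(c) with $U(z)=Y\cap B(z,\max(n,r(k+1)))$ and with $L$ depending only on $X,r,n$. If the girth is large enough, we can therefore fix $w$ as in Lemma~\ref{sampling}.

The first family gives
\begin{equation}\label{WE}
\|W\zeta\|\le\sqrt2\,\|\zeta\|\qquad(\zeta\in E^k).
\end{equation}
The range of $h(P)$ lies in $E^k$, so $\|V\|\le\sqrt2$. Also $T(x,x)\le k\|q\delta_x\|^2\le k\theta^{2k}\le1/n$ by \eqref{rows}. This proves (i). The second family, applied to the constant function $\zeta_1=|Y|^{-1/2}$ with all other coordinates zero, gives (iii).

\medskip
\noindent\emph{Step 2: the part outside $E$.}
We claim that for all $m\ge0$, all $1$-Lipschitz $f$ and all $\zeta\in E^k$,
\begin{equation}\label{leak}
\|W(1-q)P^m[f,P]\zeta\|\le5\cdot4^{-m}\|\zeta\| .
\end{equation}
For $m>k$, this follows from $\|W\|=\sqrt k$ and $\|(1-q)P^m\|\le16^{-m}$.

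Let $m\le k$, with $j,l$ as above. Put
\[
u=P^l[f,P]\zeta,\qquad\zeta'=qu,\qquad v=u-\zeta' .
\]
Then $\zeta'\in E^k$, $\|\zeta'\|\le\|\zeta\|$ and $\|v\|\le\theta^l\|\zeta\|$. The vector in \eqref{leak} is $WP^jv$. Since $P^j$ is doubly stochastic, Jensen's inequality gives
\[
\|WP^jv\|^2\le\sum_{x,z}P^j(x,z)\ip{w_x}{v(z)}^2
=\|v\|^2+\sum_z\ip{M_zv(z)}{v(z)} .
\]
The entries of $P^l[f,P]$ are bounded in modulus by those of $P^{l+1}$. Thus $v(z)=\sum_ac_a\alpha_a$ with $|c_a|\le p_a$, and so
\[
\ip{M_zv(z)}{v(z)}\le\Phi^m_z(w,(\zeta,\zeta')).
\]
The conclusion of Lemma~\ref{sampling} holds for every pair in $E^k\oplus E^k$, so it applies although $\zeta'$ depends on $f$. Together with \eqref{mean}, it yields
\[
\|WP^jv\|^2\le\bigl(\theta^{2l}+4\sqrt2\,\theta^m+2\theta^k\bigr)\|\zeta\|^2\le24\,\theta^m\|\zeta\|^2 .
\]
This proves \eqref{leak}.

\medskip
\noindent\emph{Step 3: the commutator.}
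Put $h_m(t)=t^{-m}h(t)$. Then $h_m(P)$ has range in $E^k$ and norm at most $2^m$. We have
\[
(1-q)P^m[f,P]h_{m+1}(P)=(1-q)P^mf\,h_m(P)-(1-q)P^{m+1}f\,h_{m+1}(P).
\]
The first term on the right has norm at most $8^{-m}\|f\|_\infty$, which tends to zero. Since $(1-q)h(P)=0$, telescoping gives
\[
(1-q)[f,h(P)]=\sum_{m\ge0}(1-q)P^m[f,P]h_{m+1}(P).
\]
By \eqref{ch}, \eqref{WE} and \eqref{leak},
\[
\|fV-Vf\|=\|W[f,h(P)]\|\le\sqrt2\,c_h+\sum_{m\ge0}5\cdot4^{-m}2^{m+1}=\sqrt2\,c_h+20 .
\]
As $T=VV^*$, statement (ii) holds with $C_0=2\sqrt2(\sqrt2\,c_h+20)$.
\end{proof}

\begin{theorem}\label{ql}
If $X$ does not have property A, then $C^*_{\ql}(X;H)$ contains a positive operator whose distance from every operator of finite propagation is at least $1/2$.
\end{theorem}

\begin{proof}
Let $r$ be given by Theorem~\ref{girth} for $d=2^{18}$. Choose inductively pairwise disjoint subgraphs $Y_n\subseteq\G_r(X)$ to which Proposition~\ref{block} applies with parameter $n$. Let $T_n$ be the resulting matrices, and let $T=\bigoplus_nT_n$, extended by zero to $\ell^2(X)$.

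Suppose that $A,B\subseteq X$ are non-empty and $d_X(A,B)>R$. The function $f=r^{-1}\min(d_X(\cdot,B),R)$ is $1$-Lipschitz on every $Y_n$, and
\[
\chi_A[f,T]\chi_B=(R/r)\,\chi_AT\chi_B .
\]
By (ii), $\|\chi_AT\chi_B\|\le C_0r/R$. So $T$ is quasi-local.

Fix $n$, with $k$ and $w$ as in Proposition~\ref{block}. The vectors $\eta_i(x)=|Y_n|^{-1/2}w_x(i)$, for $1\le i\le k$, are unit vectors in $\ell^2(Y_n)$. They define a state
\[
\omega_n(S)=\frac1k\sum_{i=1}^k\ip{S\eta_i}{\eta_i}
=\frac1{k|Y_n|}\sum_{x,y\in Y_n}S(x,y)\ip{w_x}{w_y}.
\]
The $i$-th coordinate of $W^*\eta_i$ is the constant unit vector, which is fixed by $h(P)$. Hence $\ip{T\eta_i}{\eta_i}=\|V^*\eta_i\|^2\ge1$, and $\omega_n(T)\ge1$.

Let $S$ have propagation at most $n$. By (iii) and (i),
\[
|\omega_n(S)|\le\max_{x\in Y_n}|S(x,x)|+\frac{2\|S\|}n
\le\|T-S\|+\frac{1+2\|S\|}n .
\]
Thus $1\le2\|T-S\|+(1+2\|S\|)/n$. Letting $n\to\infty$ gives $\|T-S\|\ge1/2$.

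This proves the theorem for $H=\C$. In general, take $T\otimes e$ with $e$ a rank-one projection. This operator is quasi-local, and it is locally compact because the $Y_n$ are finite. Compression by $1\otimes e$ preserves finite propagation, so the same distance estimate holds.
\end{proof}

\section{Main result for spaces with bounded geometry}

We now prove Theorem~\ref{intro} for both choices of coefficients.

\begin{theorem}\label{main}
Let $X$ be a discrete metric space with bounded geometry, and let $H$ be $\C$ or $\ell^2(\mathbb N)$. The following are equivalent.
\begin{enumerate}
\item[\textnormal{(1)}] $X$ has property A.
\item[\textnormal{(2)}] $C^*_{\max}(X;H)\to C^*(X;H)$ is an isomorphism.
\item[\textnormal{(3)}] $C^*(X;H)=C^*_{\ql}(X;H)$.
\item[\textnormal{(4)}] For every $r$, the finite $3$-regular subgraphs of $\G_r(X)$ have bounded girth.
\item[\textnormal{(5)}] Every bounded geometry space with a regular map to $X$ coarsely embeds into Hilbert space.
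\end{enumerate}
\end{theorem}

\begin{proof}
If (1) fails, then (2) fails by Proposition~\ref{max}, (3) by Theorem~\ref{ql}, (4) by Theorem~\ref{girth}, and (5) by Proposition~\ref{lift}.

Assume (1). Statements (2) and (3) are Theorem~\ref{known}. For (4) we use the argument of \cite{Wil11}. Choose $S$ and measures $\mu_x$ as in the definition of property A, for $r$ and $\varepsilon=1/2$. Suppose that $Y\subseteq\G_r(X)$ is a finite $3$-regular subgraph of girth greater than $N_S$. For each $z$, the function $x\mapsto\mu_x(z)$ is supported on at most $N_S$ vertices of $Y$. Each of its level sets therefore spans a forest, and has at least as many boundary edges as vertices. Summing over the level sets and over $z$ gives
\[
|Y|\le\sum_{\{x,y\}\text{ edge of }Y}\|\mu_x-\mu_y\|_1\le\tfrac34|Y|,
\]
a contradiction. So (1) and (4) are equivalent for every space with bounded geometry.

For (5), let $Z\to X$ be regular, with fibres of size at most $c$. It lifts to an injective regular map $Z\to X\times\{1,\dots,c\}$. The target is coarsely equivalent to $X$, so it has property A and satisfies (4). The injection carries $\G_r(Z)$ into $\G_{r'}(X\times\{1,\dots,c\})$ for some $r'$ depending on $r$. Hence $Z$ satisfies (4). It therefore has property A and coarsely embeds into Hilbert space.
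\end{proof}

\begin{proof}[Proof of Corollary~\ref{groups}]
Give $\Gamma$ a proper left-invariant metric. It is exact if and only if it has property A \cite{Oza00}. The algebra $\C[\Gamma;\C]$ is the algebraic crossed product of $\ell^\infty(\Gamma)$ by $\Gamma$, and its two completions are the maximal and reduced crossed products. The graphs $\G_r(\Gamma)$ are the Cayley graphs with respect to balls, and every finite subset lies in a ball. Apply Theorem~\ref{main} with $H=\C$.
\end{proof}

A box space has property A exactly when its group is amenable \cite[Proposition 11.39]{Roe03}. A finite product of non-empty spaces has property A exactly when all factors do. For products of box spaces, such as those in \cite{GLW26}, we obtain the following.

\begin{corollary}
Let $X$ be a finite product of box spaces of finitely generated residually finite groups $\Gamma_1,\dots,\Gamma_N$. If all $\Gamma_i$ are amenable, then both maps
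\[
C^*_{\max}(X)\to C^*(X)\to C^*_{\ql}(X)
\]
are isomorphisms. Otherwise neither is.
\end{corollary}

\begin{remark}
Theorem~\ref{main} compares the algebras themselves and does not determine when their $K$-theory groups agree. For coarsely embeddable spaces, the first map induces an isomorphism on $K$-theory \cite{SW13}, even when it has a kernel. The operator in Theorem~\ref{ql} is positive and its diagonal entries tend to zero, so all its entries tend to zero at infinity. Thus the failure of property A is always detected by a quasi-local ghost outside the Roe algebra.
\end{remark}

\end{document}
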